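\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{main}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem*{rmk*}{Remark}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Id}{\mathrm{Id}}

\title{Exponentially small splitting and chaos at every low energy\\ in the St{\o}rmer problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a charged particle of small speed $\e$ trapped by a magnetic dipole. To all orders in $\e$, the orbit that leaves the dipole along a field line falls back into it at the other end of the line. We prove that this connection is broken for every small $\e$, and we give an asymptotic formula for the splitting, which is exponentially small. Its Stokes constant is shown to be non-zero without numerical computation. It follows that every sufficiently low energy level contains a horseshoe and has no non-constant analytic first integral. The topological entropy is bounded below by a positive constant independent of the energy.
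\end{abstract}

\section{Introduction and main results}

The St{\o}rmer problem describes a charged particle in the field of a magnetic dipole. It was introduced to explain the aurora \cite{St}, and it remains the basic model of the radiation belts. The canonical angular momentum about the axis of the dipole is conserved. When its sign allows trapping, one can choose units in which the motion in the meridian half-plane $\rho>0$ has the Hamiltonian
\begin{equation}\label{H}
H=\frac12\left(p_\rho^2+p_z^2\right)+\frac12\left(\frac{\rho}{r^3}-\frac1\rho\right)^2,\qquad r=\sqrt{\rho^2+z^2}.
\end{equation}
We work on the level $H=\e^2/2$, so that $\e$ is the speed of the particle. For $\e<1/4$ this level has a connected component $M_\e$ of trapped orbits. It projects onto a crescent around the field line $r^3=\rho^2$, with both tips at the dipole $r=0$. The length of this field line is $2L$, where
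\[
L=\int_0^1\sqrt{1+3x^2}\,dx=1.3801\ldots
\]
For small $\e$, adiabatic theory gives the following picture.
\begin{enumerate}
\item The particle gyrates quickly about the field line, and its magnetic moment is nearly conserved.
\item If the moment is positive, the particle bounces between two mirror points, one in each hemisphere.
\item The orbit of zero moment comes out of the dipole in the south, follows the field line, and falls into the dipole in the north.
\end{enumerate}
This picture is integrable, and it persists to every order in $\e$. Whether the true motion at low energy is chaotic is therefore a question beyond all orders.

Braun \cite{Br70} used the twist theorem to construct invariant tori, which keep the moment nearly constant for all time. Orbits through the dipole go back to St{\o}rmer, and their existence and uniqueness are discussed in the survey \cite{Br81}. In 1976 Dragt and Finn \cite{DF} found numerically that the orbit leaving the dipole misses the orbit entering it. They explained how this produces homoclinic points, and concluded that the problem is insoluble. Formal calculations in plasma physics \cite{CRF,Bi} predict that the jumps of the moment are exponentially small in $1/\e$, which puts the limit $\e\to0$ out of reach of direct computation. Non-integrability has been proved by studying particular solutions \cite{AMY,KS}. Those theorems exclude a global second integral, but do not give chaotic orbits on a prescribed low energy level. To our knowledge, neither the breakdown of the connection in item 3 nor the existence of chaos at all low energies has been proved.

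We prove both, by the method of Baldom\'a, Castej\'on and Seara \cite{BCS}. They measure the breakdown of a one-dimensional heteroclinic orbit near a Hopf-zero singularity, where a fast rotation is transverse to a slow connection. They continue the two halves of the connection to a complex singularity and compare them there with solutions of a parameter-free \emph{inner system}. A linear equation then carries their difference back to the real axis. Here the gyration is the fast rotation, and the dipole replaces the two equilibria. The singularity is a complex point of the field line where the field strength vanishes.

The formula in \cite{BCS} contains a Stokes constant whose non-vanishing is left as a condition to be checked numerically. For \eqref{H} we can decide this condition. If the constant were zero, a symmetry would force a certain formal series to converge. In suitable variables this series obeys a recurrence with positive terms, and it diverges. Recurrences of definite sign have been used for the same purpose in other problems, for instance in \cite{GS}.

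Our first result is the splitting formula.

\begin{main}\label{A}
For every sufficiently small $\e>0$, the level $M_\e$ contains exactly one orbit $\Gamma^+$ that falls into the dipole from $z>0$, and exactly one orbit $\Gamma^-$ that comes out of the dipole into $z<0$. The last crossing of the equator $z=0$ by $\Gamma^+$ and the first crossing by $\Gamma^-$ take place at the same point. Their radial momenta there are
\[
p_\rho^\pm=\mp\big(\Theta+o(1)\big)\,\e^{7/8}\exp\Big(-\frac{3\sqrt3}{16\,\e}\Big)\qquad(\e\to0),
\]
where $\Theta$ is a non-zero real constant.
\end{main}

The second result turns this splitting into chaos.

\begin{main}\label{B}
For every sufficiently small $\e>0$, the level $M_\e$ contains a compact invariant set on which the flow has topological entropy at least
\[
\frac{\sqrt3}{8L}-O(\e),\qquad\text{where}\quad \frac{\sqrt3}{8L}=0.1568\ldots
\]
On this set, modulo the reflection $z\mapsto-z$, the map between consecutive crossings of the equator has as a factor a full shift on at least $\exp(\sqrt3/(4\e))$ symbols.
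\end{main}

\begin{cor*}
For every sufficiently small $\e>0$, the level $M_\e$ contains a hyperbolic periodic orbit with a transverse homoclinic orbit, and every real-analytic first integral on $M_\e$ is constant.
\end{cor*}

Although the direct connection is broken, longer ones occur at arbitrarily low energies.

\begin{main}\label{C}
There is a sequence $\e_n\to0$ for which $\Gamma^-$ falls back into the dipole after crossing the equator exactly twice.
\end{main}

\begin{rmk*}
The horseshoe is exponentially thin, but its orbits gyrate an exponentially large number of times in each bounce. This is why the entropy bound does not tend to zero. We do not estimate how small $\e$ must be, and we make no claim about the measure of the chaotic set.
\end{rmk*}

\section{Sketch of the proof}

This section states the intermediate results. Their proofs occupy Sections \ref{sec:outer}--\ref{sec:passage}, and Section \ref{sec:end} deduces the main theorems. Throughout, $\e$ is small, and $C$ and the constants in $O(\cdot)$ and $\asymp$ do not depend on it. On $\C^2$ we use the Hermitian norm.

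\subsection{Set-up and notation}

We use the orthogonal dipole coordinates
\[
\chi=\frac{z}{r^3}\in\R,\qquad \psi=1+y=\frac{\rho^2}{r^3}>0 .
\]
Put $x=z/r$, $c=1-x^2$ and $D=1+3x^2$, and let $B=|\nabla\chi|$ be the field strength. Then $|\nabla\psi|=\rho B$, and
\begin{equation}\label{coords}
\frac{x}{c^2}=\frac{\chi}{\psi^2},\qquad r=\frac c\psi,\qquad \rho=\frac{c^{3/2}}{\psi},\qquad B=\frac{\psi^3D^{1/2}}{c^3}.
\end{equation}
The Hamiltonian becomes $H=\frac12B^2p_\chi^2+\frac12B^2\rho^2p_\psi^2+\frac12y^2/\rho^2$. On the level $H=\e^2/2$, the variables
\[
Y=\frac{y}{\e\rho},\qquad Z=\frac{B\rho\,p_\psi}{\e},\qquad W=\frac{Bp_\chi}{\e}
\]
satisfy $Y^2+Z^2+W^2=1$. On the equator, $p_\rho=-\e Z$ and $p_z=\e W$. In the time $\tau$ given by $d\tau=B\,dt$, Hamilton's equations read
\begin{equation}\label{flow}
\begin{aligned}
\chi_\tau&=\e W,& Y_\tau&=Z-\e Y(k_3W+k_4Z),\\
W_\tau&=\e(k_1WZ-k_2Z^2+k_3Y^2),\qquad& Z_\tau&=-Y+\e(k_2ZW-k_1W^2+k_4Y^2).
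\end{aligned}
\end{equation}
From $\partial_\chi x=c^3/(\psi^2D)$ and $\partial_\psi x=-2xc/(\psi D)$, the coefficients are
\begin{equation}\label{k}
\begin{aligned}
k_1&=\rho\,\partial_\psi\log B=\frac{3(1+x^2)c^{5/2}}{\psi^2D^2},\qquad& k_2&=\partial_\chi\log(B\rho)=\frac{6x(1+x^2)c^2}{\psi^2D^2},\\
k_3&=\partial_\chi\log\rho=-\frac{3xc^2}{\psi^2D},& k_4&=\partial_\psi\rho=\frac{(3x^2-1)c^{3/2}}{\psi^2D}.
\end{aligned}
\end{equation}
We regard them as functions of $(\chi,Y)$, by solving $y=\e Y\rho(\chi,y)$ for the small root $y$ (see Lemma \ref{coef}). Then $M_\e$ is identified with $\R\times S^2$, and the dipole with the two ends $\chi=\pm\infty$. We write $k_j^0(\chi)$ and $B_0(\chi)$ for the values at $y=0$. Note that $B_0(0)=1$ and $B_0'/B_0=k_2^0-k_3^0$.

The functions $k_1,k_4$ are even in $\chi$, and $k_2,k_3$ are odd. So \eqref{flow} is invariant under the reflection $(\chi,W)\mapsto(-\chi,-W)$. It is also invariant under the time reversal $(\tau,Z,W)\mapsto(-\tau,-Z,-W)$.

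Where $W>0$ we take $\chi$ as the independent variable. With $v=(Y,Z)$ and $W=(1-Y^2-Z^2)^{1/2}$, we obtain
\begin{equation}\label{outer}
\frac{dv}{d\chi}=\frac1\e Jv+f(\chi,v),\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},
\end{equation}
where
\[
f=\frac1\e\Big(\frac1W-1\Big)Jv+\begin{pmatrix}-k_3Y-k_4YZ/W\\ k_2Z-k_1W+k_4Y^2/W\end{pmatrix}.
\]

\subsection{Complex parameterizations in the outer domains}

On the field line $y=0$, the function $D$ vanishes at $x=\pm i/\sqrt3$. These points correspond to $\chi=\pm i\chi_*$, with
\[
\chi_*=\frac{3\sqrt3}{16}.
\]
For a large constant $\kappa$, define the sectors
\[
\cD^+=\{\chi\in\C:\ |\im\chi|<\chi_*-\kappa\e+\re\chi\},\qquad \cD^-=-\cD^+ .
\]
We use the weights $w=\min_\pm|\chi\mp i\chi_*|$ and $\varpi=w^{-2}+w^{-3/2}$. In $\cD^\pm$ one has $w\ge\kappa\e/2$.

\begin{lem}\label{coef}
Let $\kappa$ be large. For $\chi\in\cD^+$ and $|Y|\le1$, the functions $y$ and $k_j$ are holomorphic in $(\chi,Y)$. With $C$ independent of $\kappa$, they satisfy
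\begin{gather*}
|y|\le C\e|Y|(1+w)^{-3/4},\qquad |k_1|+|k_2|+|k_3|\le Cw^{-1},\qquad |k_4|\le Cw^{-3/4},\\
|\partial_Yk_j|\le C\e\varpi\quad(1\le j\le4),\qquad |(k_2^0)'|+|(k_3^0)'|\le Cw^{-2}.
\end{gather*}
\end{lem}

\begin{thm}\label{thm:outer}
For $\kappa$ large enough, equation \eqref{outer} has a holomorphic solution $v^+=(Y^+,Z^+)$ on $\cD^+$, real for real $\chi$, such that
\[
|v^+|\le C\e/w\qquad\text{and}\qquad |v^+|\le1/2 .
\]
\end{thm}

We fix $\kappa$ from now on. By symmetry,
\[
v^-(\chi)=\big(Y^+(-\chi),-Z^+(-\chi)\big)
\]
is a solution on $\cD^-$. The functions $v^\pm$ will parameterize $\Gamma^\pm$. Since
\begin{equation}\label{diff0}
v^+(0)-v^-(0)=\big(0,\,2Z^+(0)\big),
\end{equation}
the splitting is measured by the single number $Z^+(0)$.

The next lemma puts the equation for a difference of solutions in a convenient form. We use it along both the imaginary and the real axis. Let
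\[
S=\frac{k_2^0+k_3^0}{4}\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\text{so that}\quad S(0)=0,\quad |S|\le C/w .
\]

\begin{lem}\label{linear}
Let $v_1,v_2$ solve \eqref{outer} along a segment in $\cD^+$, with $|v_1|,|v_2|\le1/2$. Define $u$ by $v_1-v_2=B_0^{1/2}(\Id+\e S)\,u$. Then
\[
\frac{du}{d\chi}=\Big(\frac1\e J+R\Big)u,\qquad |R|\le C\Big(\e\varpi+\frac{|v_1|^2+|v_2|^2}{\e}\Big).
\]
\end{lem}

\subsection{The inner system}

At distance $O(\e)$ from $i\chi_*$, the bound in Theorem \ref{thm:outer} no longer tends to zero with $\e$. Setting $\chi=i\chi_*+\e s$ and letting $\e\to0$ in \eqref{outer} leads to the inner system
\begin{equation}\label{inner}
\frac{dY}{ds}=\frac ZW,\qquad \frac{dZ}{ds}=-\frac YW+\frac{Z+iW}{4(s-iY)},\qquad W=(1-Y^2-Z^2)^{1/2}.
\end{equation}
The sectors $\cD^\pm$ become the half-planes $\cH^\pm=\{\im s<\pm\re s-\kappa\}$.

\begin{thm}\label{thm:inner}
\begin{enumerate}
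\item On a horizontal half-line, \eqref{inner} has at most one solution that is $O(1/|s|)$ at infinity.
\item System \eqref{inner} has no holomorphic solution on $\cH^+\cup\cH^-$ that is $O(1/|s|)$.
\end{enumerate}
\end{thm}

\subsection{Matching with the outer solutions}

\begin{thm}\label{thm:match}
As $\e\to0$, the functions $v^\pm(i\chi_*+\e s)$ converge, locally uniformly on $\cH^\pm$, to solutions $v_0^\pm=(Y_0^\pm,Z_0^\pm)$ of \eqref{inner} with $|v_0^\pm|\le C/|s|$.
\end{thm}

By part 2 of Theorem \ref{thm:inner}, $v_0^+$ and $v_0^-$ do not coincide on $\cH^+\cap\cH^-$.

\subsection{The asymptotic formula}

Let $b>0$ be defined by $b^8=4\sqrt3\,(3/4)^9$.

\begin{thm}\label{thm:split}
The limit
\[
\Theta=b^{-1}\lim_{\sigma\to+\infty}\sigma^{-1/8}e^{\sigma}\,(Z_0^+-Z_0^-)(-i\sigma)
\]
exists, and it is real and non-zero. Moreover,
\[
Z^+(0)=(\Theta+o(1))\,\e^{-1/8}e^{-\chi_*/\e}.
\]
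\end{thm}

\subsection{The passage near the dipole}

For real orbits we identify $(Y,Z)$ with $Y+iZ$. The section $\Sigma=\{\chi=0,\ W>0\}$ is then the open unit disc. It contains the points $p^\pm=v^\pm(0)$, and $p^-=\overline{p^+}$.

An orbit starting near $p^+$ has a very small moment. It comes very close to the dipole and gyrates many times before it is reflected.

\begin{thm}\label{thm:passage}
There is a constant $\gamma>0$ for which the following holds.
\begin{enumerate}
\item The orbit of $p^+$ is the only one in $M_\e$ along which $\chi\to+\infty$ in forward time.
\item Let $v\in\Sigma$, with $0<a:=|v-p^+|\le\e^8$. The orbit of $v$ turns back once and returns to $\chi=0$, with $W<0$, after a time $t=\frac{2L}{\e}(1+O(\e))$. The value $T(v)$ of $Y+iZ$ on its return satisfies
\[
T(v)-p^-=(1+O(\e))\,e^{-i\vartheta}(v-p^+),\qquad \vartheta=\frac{\gamma}{\e\,a^{4/3}}\,(1+O(\e)),
\]
where the factors $1+O(\e)$ are real.
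\item At the turning point, $Y+iZ=e^{-i\vartheta_0}(v-p^+)/a$, with $\vartheta_0=\frac12\vartheta\,(1+O(\e))$ real.
\end{enumerate}
The functions $\vartheta$ and $\vartheta_0$ are continuous in $(v,\e)$.
\end{thm}

Thus $T$ is the map between consecutive crossings of the equator, modulo the reflection, and $T^2$ is the Poincar\'e map of $\Sigma$. It sends circles about $p^+$ approximately to circles about $p^-$, with a very strong twist. When $p^+\neq p^-$, suitable annuli about the two points are linked, and this gives the horseshoe. The mechanism is that of \cite{DF}, and it is related to linked twist maps \cite{De}.

\section{Proof of Theorem \ref{thm:outer} and of Lemmas \ref{coef} and \ref{linear}}\label{sec:outer}

We use the Earle--Hamilton theorem \cite{EH}: a holomorphic map from an open ball of a complex Banach space into a smaller concentric ball has a unique fixed point.

\begin{proof}[Proof of Lemma \ref{coef}]
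The rational map $x\mapsto\xi=x/(1-x^2)^2$ has derivative $D/c^3$. Its critical values are $\pm i\chi_*$, $\infty$, and the image $0$ of $x=\infty$. The inverse branch with $x(0)=0$ is regular at $0$. It therefore continues to the plane slit along $\{it:t\in\R,\ |t|\ge\chi_*\}$, where it is odd and $c,D\ne0$.

This branch sends the segment $(0,i\chi_*)$ onto $(0,i/\sqrt3)$, and the positive axis onto $(0,1)$. Hence $x\to1$ as $\xi\to\infty$ in the right half-plane, and $x\to x_*=i/\sqrt3$ as $\xi\to i\chi_*$. Since $d(D^2)/d\xi=12xc^3$, we have
\begin{equation}\label{D2}
D^2=12\,x_*c_*^3\,(\xi-i\chi_*)(1+o(1))\quad\text{as }\xi\to i\chi_*,\qquad c_*=4/3 .
\end{equation}

A point $\chi\in\cD^+$ is at distance at least $w/\sqrt2$ from the slits. By \eqref{D2} and the identity $c^2=x/\xi$, on the disc $|\xi-\chi|\le w/2$ we get
\[
|x|\le C,\qquad |c|\asymp(1+w)^{-1/2},\qquad |D|\asymp\min(w,1)^{1/2}.
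\]
For a small constant $\delta$, the point $\xi=\chi/\psi^2$ lies in this disc whenever $|y|<\delta\min(w,1)$. For such $y$, formulas \eqref{coords} and \eqref{k} give $|\rho|\le C(1+w)^{-3/4}$ and the stated bounds on the $k_j$. Cauchy's estimate gives the bound on $(k_2^0)'$ and $(k_3^0)'$.

If $|Y|\le2$ and $\kappa$ is large, the map $y\mapsto\e Y\rho(\chi,y)$ sends the disc $|y|<\delta\min(w,1)$ into the disc of half the radius. Its fixed point is holomorphic in $(\chi,Y)$ and satisfies the stated bound. Finally, Cauchy's estimates in $Y$ and in $y$ give, for $|Y|\le1$,
\[
|\partial_Yk_j|\le C\e(1+w)^{-3/4}\,\frac{w^{-1}+w^{-3/4}}{\min(w,1)}\le C\e\varpi. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:outer}]
In the components $v_\pm=Y\pm iZ$, equation \eqref{outer} reads $v_\pm'=\mp i\e^{-1}v_\pm+f_\pm$, where $f_\pm=f_1\pm if_2$. It is solved by any fixed point of the operator $\mathcal F$ defined by
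\[
(\mathcal Fv)_\pm(\chi)=-\int_0^{e^{\pm i\pi/4}\infty}e^{\pm i\zeta/\e}\,f_\pm\big(\chi+\zeta,v(\chi+\zeta)\big)\,d\zeta .
\]
Both rays stay in $\cD^+$. Along them $|e^{\pm i\zeta/\e}|=e^{-|\zeta|/(\sqrt2\,\e)}$, and $w(\chi)\le(1+|\zeta|/\e)\,w(\chi+\zeta)$ because $w\ge\e$. In the space of holomorphic functions on $\cD^+$ with norm $\|v\|=\e^{-1}\sup w|v|$, it follows that
\[
\|\mathcal Fv\|\le C\sup_{\cD^+}w\,|f(\cdot,v)| .
\]
For $|v|\le1/2$, Lemma \ref{coef} gives $|f|\le C(w^{-1}+\e^{-1}|v|^3+w^{-3/4}|v|^2)$. Hence, on a ball $\|v\|<m$ with $m\le\kappa/4$, the operator $\mathcal F$ is holomorphic and
\[
\|\mathcal Fv\|\le C_0\big(1+m^3\kappa^{-2}+m^2\e^{1/4}\big),
\]
where $C_0$ is independent of $m$ and $\kappa$. Take $m=4C_0$, then $\kappa$ large, then $\e$ small. The right-hand side is at most $3C_0$, so $\mathcal F$ has a unique fixed point in the ball. It is real on the real axis, because $\mathcal F$ commutes with $v\mapsto\overline{v(\bar\chi)}$.
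\end{proof}

\begin{proof}[Proof of Lemma \ref{linear}]
For $|v|\le1/2$, Lemma \ref{coef} gives
\[
D_vf=\diag(-k_3^0,k_2^0)+O\big(\e\varpi+\e^{-1}|v|^2+(w^{-1}+w^{-3/4})|v|\big).
\]
The last error term is bounded by a constant times the sum of the other two. By the mean value theorem,
\[
(v_1-v_2)'=\big(\e^{-1}J+\diag(-k_3^0,k_2^0)+R_0\big)(v_1-v_2),
\]
where $R_0$ obeys the bound claimed for $R$. Now
\[
\diag(-k_3^0,k_2^0)=\frac{B_0'}{2B_0}\Id-[J,S],
\]
and $|\e S|\le1/2$ since $\kappa$ is large. Substituting $v_1-v_2=B_0^{1/2}(\Id+\e S)u$ gives
\[
R=(\Id+\e S)^{-1}\big(R_0(\Id+\e S)-\e[J,S]S-\e S'\big).
\]
The terms $\e[J,S]S$ and $\e S'$ are $O(\e w^{-2})$.
\end{proof}

\section{Proof of Theorem \ref{thm:inner}}

\subsection{Uniqueness}

Let $u$ be the difference of two solutions that are $O(1/|s|)$ on a horizontal half-line. It satisfies
\[
\frac{du}{ds}=\Big(J+\diag\Big(0,\frac1{4s}\Big)+O(|s|^{-2})\Big)u .
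\]
The matrix $J$ is real and antisymmetric. So, if $u\not\equiv0$, the derivative of $\log|u|$ towards infinity along the half-line is at least $-\frac1{4|s|}-C|s|^{-2}$. Then $|u|\ge C^{-1}|s|^{-1/4}$ far out on the half-line, which contradicts $u=O(1/|s|)$.

\subsection{The two inner solutions cannot coincide}

Suppose that $(Y,Z)$ is a holomorphic solution on
\[
\cH=\cH^+\cup\cH^-=\{\im s<|\re s|-\kappa\},
\]
and that it is $O(1/|s|)$. By inspection of \eqref{inner}, $(-Y(-s),Z(-s))$ is a solution on $-\cH$. The set $\cH\cap(-\cH)$ consists of two sectors, each containing a real half-line. By part 1 the two solutions agree on both sectors. Since $\cH\cup(-\cH)$ is the complement of a square, $(Y,Z)$ extends holomorphically to a neighbourhood of $s=\infty$, and it vanishes at $\infty$.

Introduce
\[
\sigma=is+Y,\qquad U=W-iZ,\qquad Q=U^2 .
\]
Then $1/\sigma$ is a local coordinate at infinity. The second equation in \eqref{inner} becomes $dZ/ds=-Y/W-U/(4\sigma)$. Using $W\,dW=-Y\,dY-Z\,dZ$, we find
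\[
\frac{d\sigma}{ds}=\frac{iU}{W},\qquad \frac{dW}{ds}=\frac{ZU}{4\sigma W},\qquad \frac{dU}{ds}=\frac iW\Big(Y+\frac{U^2}{4\sigma}\Big).
\]
Also $U(W+iZ)=1-Y^2$, so that $2iZU=1-Y^2-Q$. With $\sigma$ as the independent variable, the system is therefore
\begin{equation}\label{QY}
2Y=\frac{dQ}{d\sigma}-\frac Q{2\sigma},\qquad Q-1=2Q\,\frac{dY}{d\sigma}-Y^2 .
\end{equation}

The function $Q$ has a convergent expansion $Q=\sum_{n\ge0}q_n\sigma^{-n}$ with $q_0=1$. Put $\nu_n=n+\frac12$. The first equation in \eqref{QY} gives
\[
Y=-\frac12\sum_{n\ge0}\nu_nq_n\sigma^{-n-1}.
\]
The second then gives $q_1=0$ and, after symmetrizing in the two indices,
\begin{equation}\label{rec}
q_{N+2}=\sum_{n+m=N}\Big(\frac{\nu_n^2+\nu_m^2}{2}+\frac{\nu_n+\nu_m}{4}-\frac{\nu_n\nu_m}{4}\Big)q_nq_m\qquad(N\ge0).
\end{equation}
Each bracket in \eqref{rec} is at least $\frac38(\nu_n^2+\nu_m^2)$. By induction every $q_n$ is non-negative. Keeping only the term $(n,m)=(N,0)$, we get
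\[
q_{N+2}\ge\frac38\Big(N+\frac12\Big)^2q_N .
\]
Since $q_0=1$, the series has radius of convergence zero. This contradiction proves part 2. \qed

\section{Proof of Theorem \ref{thm:match}}

Let $\chi=i\chi_*+\e s$, with $s$ in a compact subset of $\cH^+$ and $|Y|\le1$. As $\e\to0$, we have $y=\e Y(\rho_*+o(1))$, where $\rho_*=c_*^{3/2}$. Since $2\chi_*\rho_*=1$,
\[
\xi-i\chi_*=\frac{\chi}{(1+y)^2}-i\chi_*=\e\,(s-iY+o(1)).
\]
Inserting this in \eqref{D2} and \eqref{k} gives, uniformly,
\[
\e k_1\to\frac{3(1+x_*^2)c_*^{5/2}}{12x_*c_*^3(s-iY)}=\frac{-i}{4(s-iY)},\qquad
\e k_2\to\frac{6x_*(1+x_*^2)c_*^2}{12x_*c_*^3(s-iY)}=\frac1{4(s-iY)},
\]
while $\e k_3\to0$ and $\e k_4\to0$. So \eqref{outer}, written in the variable $s$, converges to \eqref{inner}.

By Theorem \ref{thm:outer}, the functions $v^+(i\chi_*+\e s)$ are bounded by $\min(1/2,C/|s|)$ on each compact subset of $\cH^+$, once $\e$ is small. By Montel's theorem, every sequence $\e\to0$ has a subsequence along which they converge to a solution of \eqref{inner} with the same bound. Part 1 of Theorem \ref{thm:inner} shows that the limit does not depend on the sequence. By parity, Lemma \ref{coef} also holds on $\cD^-$, and the same argument applies to $v^-$. \qed

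\section{Proof of Theorem \ref{thm:split}}

We apply Lemma \ref{linear} to $v^+$ and $v^-$ on the segment $\chi=i\lambda$, $0\le\lambda<\chi_*-\kappa\e$. There $w=\chi_*-\lambda$ and $|R|\le C\e/w^2$, so
\[
\int_0^\lambda|R|\le C\e/w\le C .
\]
By \eqref{diff0}, the initial value is $u(0)=(0,2Z^+(0))$. The function $g(\lambda)=e^{-\lambda/\e}u(i\lambda)$ solves
\[
\frac{dg}{d\lambda}=\Big(\frac{iJ-\Id}{\e}+iR\Big)g .
\]
The matrix $iJ$ is Hermitian, with eigenvectors $(\pm i,1)$ for the eigenvalues $\pm1$. Hence $e^{\lambda(iJ-\Id)/\e}$ has norm one for $\lambda\ge0$. Variation of constants and Gronwall's inequality give
\[
g(\lambda)=Z^+(0)\Big[(i,1)+e^{-2\lambda/\e}(-i,1)+O(\e/w)\Big].
\]

Now take $\lambda=\chi_*-\e\sigma$, with $\sigma>\kappa$ fixed. By \eqref{coords} and \eqref{D2},
\[
B_0^{1/2}(i\lambda)=b\,(\e\sigma)^{1/8}(1+o(1)),
\]
and $\e S=O(1/\sigma)$. Put $\Theta_\e=\e^{1/8}e^{\chi_*/\e}Z^+(0)$, which is real. By Theorem \ref{thm:match}, as $\e\to0$,
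\begin{equation}\label{stokes}
(v_0^+-v_0^-)(-i\sigma)+o(1)=b\,\sigma^{1/8}e^{-\sigma}\,\Theta_\e\Big[(i,1)+O(1/\sigma)+o(1)\Big].
\end{equation}
The constant in $O(1/\sigma)$ is independent of $\sigma$ and $\e$.

One large value of $\sigma$ in \eqref{stokes} shows that $\Theta_\e$ is bounded. If $\Theta$ is any limit point of $\Theta_\e$ as $\e\to0$, then
\[
(v_0^+-v_0^-)(-i\sigma)=b\,\sigma^{1/8}e^{-\sigma}\,\Theta\,\big[(i,1)+O(1/\sigma)\big]\qquad\text{for all }\sigma>\kappa .
\]
Letting $\sigma\to\infty$ identifies $\Theta$ with the limit in the statement. In particular, $\Theta_\e$ converges.

If $\Theta=0$, then $v_0^+=v_0^-$ on a ray, and hence on $\cH^+\cap\cH^-$. The two functions would define a solution on $\cH^+\cup\cH^-$, contrary to Theorem \ref{thm:inner}. \qed

\section{Proof of Theorem \ref{thm:passage}}\label{sec:passage}

In this section all orbits are real, and $J$ acts on $Y+iZ$ as multiplication by $-i$. For $\chi\ge0$ we have $w\asymp1+\chi$ and $B_0\asymp w^{3/2}$.

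Up to a height $\chi_1$ we follow the orbit by its deviation from $v^+$. Beyond $\chi_1$ the gyration is large enough for the magnetic moment to be used directly.

\subsection{The magnetic moment at large $\chi$}

For $\chi\ge1$, formulas \eqref{coords} and \eqref{k} give
\begin{equation}\label{far}
\begin{gathered}
B_0=2\chi^{3/2}\big(1+O(\chi^{-1/2})\big),\qquad k_2^0=\frac3{4\chi}+O(\chi^{-3/2}),\qquad k_3^0=-\frac3{4\chi}+O(\chi^{-3/2}),\\
B/B_0=1+O(y),\qquad k_j-k_j^0=O(y/\chi)\quad(j=2,3).
\end{gathered}
\end{equation}
Define
\[
\ell=\frac{B_0'}{B_0},\qquad P=Y^2+Z^2,\qquad V=\frac{B_0}{B}W,\qquad \Pi=1-V^2,\qquad \eta=\chi^{-1/2}+\e\chi^{-3/4}P^{-1/2}.
\]
Lemma \ref{coef} gives $|y|\le C\eta P$. From \eqref{flow} and the identity $(\log B)_\tau=\e\big((k_2-k_3)W+k_1Z\big)$, we obtain
\[
V_\tau=\e\,\frac{B_0}{B}\Big(-k_2Z^2+k_3Y^2+(\ell-k_2+k_3)W^2\Big).
\]
The term containing $k_1$ has cancelled. Together with \eqref{far}, this shows that when $\eta$ is below a fixed small constant,
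\begin{equation}\label{adiab}
\Pi=P\,(1+O(\eta)),\qquad V_\tau=-\tfrac12\e\,\ell\,\Pi\,(1+O(\eta)),\qquad \chi_\tau=\e V(1+O(\eta)).
\end{equation}
Consequently,
\begin{equation}\label{moment}
(\log\Pi)_\tau=(1+O(\eta))\,(\log B_0)_\tau .
\end{equation}
Equations \eqref{flow} and Lemma \ref{coef} also give
\begin{equation}\label{rot}
\big(\arg(Y+iZ)\big)_\tau=-1+O(\eta+\e).
\end{equation}

\subsection{Uniqueness of the orbit entering the dipole}

Choose constants $K$ and $\chi_0$ such that $\eta$ is small whenever $\chi\ge\chi_0$ and $P\ge K\e^2\chi^{-3/2}$. Consider an orbit with $\chi\to+\infty$.

At a zero of $W$ with $\chi\ge\chi_0$ we have $P=1$, so $V_\tau<0$ by \eqref{adiab}. Thus $W$ can change sign only from positive to negative, and so it is eventually positive.

Suppose that $P\ge4K\e^2\chi^{-3/2}$ at some later time. By \eqref{moment}, $\Pi$ then grows at least as fast as $B_0^{1/2}$, and this growth keeps $P$ above $K\e^2\chi^{-3/2}$. That is impossible, since $\Pi\le1$. Therefore $|v|^2\le4K\e^2\chi^{-3/2}$ for large $\chi$.

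Apply Lemma \ref{linear} to $v$ and $v^+$. The matrix $R$ is integrable at infinity. So either $v=v^+$, or $|v-v^+|$ grows like $B_0^{1/2}$. The second case is excluded, which proves part 1.

It also follows that $v^+$ depends continuously on $\e$, locally uniformly in $\chi$. Indeed, by Montel's theorem and the bound in Theorem \ref{thm:outer}, every limit of these solutions is an orbit with $\chi\to+\infty$.

\subsection{From the equator to $\chi_1$}

Let $v(0)=p^++u_0$ with $|u_0|=a\le\e^8$, and put $\chi_1=a^{-7/10}$. Apply Lemma \ref{linear} to $v$ and $v^+$ on $[0,\chi_1]$. As long as $|u|\le2a$, we have
\[
|v|\le C\e/w+Caw^{3/4}\le C\e,
\]
and
\[
\int|R|\,d\chi\le C\e+C\e^{-1}a^2\chi_1^{5/2}=C\e+C\e^{-1}a^{1/4}\le C\e .
\]
By Gronwall's inequality, $u=e^{-i\chi/\e}u_0\,(1+O(\e))$ on the whole interval.

At $\chi_1$ we have $|v^+|\le C\e a^{7/10}$, while $aB_0^{1/2}\asymp a^{19/40}$. Hence
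\begin{equation}\label{up}
v(\chi_1)=B_0^{1/2}(\chi_1)\,e^{-i\chi_1/\e}\,u_0\,(1+O(\e)).
\end{equation}
The estimate also works backwards. A solution with $|v(\chi_1)|=aB_0^{1/2}(\chi_1)(1+O(\e))$ extends to $\chi=0$, and it satisfies \eqref{up} with $u_0=v(0)-p^+$.

Since $d\chi/B_0=D^{1/2}dx$ on the field line, this part of the orbit takes the time
\begin{equation}\label{time1}
\int_0^{\chi_1}\frac{d\chi}{\e WB}=\frac L\e\,(1+O(\e)).
\end{equation}

\subsection{The bounce}

At $\chi_1$ we have $P=a^2B_0(1+O(\e))$. As long as $\chi\ge\chi_1$ and $\frac12\le P/(a^2B_0)\le2$,
\[
\eta\le C\big(\chi^{-1/2}+\e a^{-1}\chi^{-3/2}\big)\le C\e .
\]
By \eqref{adiab}, $V$ is strictly decreasing, so $\chi$ has at most two intervals of monotonicity. By \eqref{moment}, the total variation of $\log(\Pi/B_0)$ is then at most
\[
C\int_{\chi_1}^\infty\big(\chi^{-1/2}+\e a^{-1}\chi^{-3/2}\big)\frac{d\chi}{\chi}\le C\e .
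\]
Therefore, for as long as the orbit stays in $\chi\ge\chi_1$,
\begin{equation}\label{cons}
P=a^2B_0\,(1+O(\e)),\qquad \Pi=a^2B_0\,(1+O(\e)).
\end{equation}
Since $\Pi\le1$, the coordinate $\chi$ remains bounded, and $V_\tau$ remains below a negative constant. So the orbit turns back once and returns to $\chi_1$, with $W<0$. At both passages through $\chi_1$ we have $\Pi\asymp a^{19/20}$.

By \eqref{far} and \eqref{cons}, $\chi=(\Pi/(2a^2))^{2/3}(1+O(\e))$. Then \eqref{adiab} gives
\[
d\tau=\frac{4\chi\,|dV|}{3\e\,\Pi}\,(1+O(\e))=\frac{4\,|dV|}{3\e\,(2a^2)^{2/3}(1-V^2)^{1/3}}\,(1+O(\e)).
\]
The parts of the bounce before and after the turning point thus each last
\begin{equation}\label{half}
\frac{\gamma}{2\e\,a^{4/3}}\,(1+O(\e))\quad\text{in the time }\tau,\qquad \gamma=\frac{2^{4/3}}{3}\int_{-1}^1\frac{dV}{(1-V^2)^{1/3}} .
\end{equation}
By \eqref{rot}, $Y+iZ$ turns clockwise during each part through an angle with the same asymptotic value. In the time $t$, the bounce lasts at most
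\begin{equation}\label{time2}
C\e^{-1}a^{2/3}\int\Pi^{-4/3}|dV|\le C\e^{-1}\chi_1^{-1/2}\le C .
\end{equation}

\subsection{End of the proof}

Let $v_1$ be the value of $Y+iZ$ at the second passage through $\chi_1$. The time-reversed orbit passes through $\chi_1$ with the value $\bar v_1$ and with $W>0$. By \eqref{cons}, the backward form of \eqref{up} applies to it. After complex conjugation, this shows that the orbit reaches the equator and that
\[
T(v)-p^-=B_0^{-1/2}(\chi_1)\,e^{-i\chi_1/\e}\,v_1\,(1+O(\e)).
\]
Combine this with \eqref{up} and \eqref{cons}. Define $\vartheta$ as the sum of $2\chi_1/\e$ and the clockwise angle swept during the bounce, minus the principal arguments of the two complex factors $1+O(\e)$. Define $\vartheta_0$ in the same way from the part of the orbit up to the turning point, where $P=1$.

Since $\chi_1\le\e a^{-4/3}$, the asymptotics of $\vartheta$ and $\vartheta_0$ follow from \eqref{half}. Both functions are continuous, because the orbit crosses $\chi=\chi_1$, $W=0$ and $\chi=0$ transversally. The return time follows from \eqref{time1} and \eqref{time2}. \qed

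\section{Proof of the main results}\label{sec:end}

Theorem \ref{A} follows from Theorem \ref{thm:split}, part 1 of Theorem \ref{thm:passage}, the two symmetries, and the relation $p_\rho=-\e Z$ on the equator.

In what follows we set
\[
\Delta=|p^+-p^-|=2|Z^+(0)|\asymp\e^{-1/8}e^{-\chi_*/\e}.
\]
For small $\e$ we have $0<2\Delta<\e^8$. The points $p^\pm$ lie on the vertical line $Y=Y^+(0)$.

\begin{proof}[Proof of Theorem \ref{B}]
We use a standard argument on crossing paths; compare \cite{KY}. Let $r_\pm(v)=|v-p^\pm|$ and
\[
\cR=\big\{\Delta\le r_+\le\tfrac32\Delta,\quad \Delta\le r_-\le\tfrac32\Delta,\quad Y\ge Y^+(0)\big\}.
\]
This is a compact curvilinear rectangle that does not meet the line through $p^\pm$. A \emph{crossing} is a path in $\cR$ that joins $r_+=\Delta$ to $r_+=\frac32\Delta$.

On $\cR$ put $\Phi=\arg(v-p^+)-\vartheta$, with the argument taken in $(-\pi/2,\pi/2)$. Then $\Phi$ is a continuous determination of $\arg(T(v)-p^-)$. The sets
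\[
\cR_j=\{v\in\cR:\ T(v)\in\cR,\ |\Phi(v)+2\pi j|\le\pi/2\},\qquad j\in\mathbb Z,
\]
are compact and pairwise disjoint.

Every crossing has a subpath that joins $r_+=1.1\Delta$ to $r_+=1.4\Delta$ and stays between these values. By Theorem \ref{thm:passage}, its image lies in the annulus $\Delta<r_-<\frac32\Delta$. At its two ends, $-\Phi$ takes the values
\[
\gamma\e^{-1}(1.1\Delta)^{-4/3}(1+O(\e))\qquad\text{and}\qquad\gamma\e^{-1}(1.4\Delta)^{-4/3}(1+O(\e)).
\]
Hence there is a finite set $\mathcal J\subset\mathbb Z$, independent of the crossing, with the following property. For each $j\in\mathcal J$, the function $\Phi+2\pi j$ runs exactly through $[-\pi/2,\pi/2]$ on some smaller subpath. For small $\e$ the cardinality of $\mathcal J$ satisfies
\[
N\ge C^{-1}\e^{-1}\Delta^{-4/3}\ge e^{\sqrt3/(4\e)} .
\]

The image of this smaller subpath lies in the half of the annulus where $Y\ge Y^+(0)$. Its endpoints lie on the line through $p^\pm$, on opposite sides of $p^-$. At one of them $r_+<\Delta/2$, and at the other $r_+>2\Delta$. So the image contains a crossing. We have shown that, for each $j\in\mathcal J$, every crossing has a subpath in $\cR_j$ whose image is a crossing.

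By induction, every finite word in $\mathcal J$ is the itinerary of some point. By compactness, so is every bi-infinite word. The compact $T$-invariant set
\[
\Lambda=\bigcap_{n\in\mathbb Z}T^{-n}\Big(\bigcup_{j\in\mathcal J}\cR_j\Big)
\]
therefore has the full shift on $N$ symbols as a factor.

The orbits through $\Lambda$ and through its mirror image form a compact invariant subset of $M_\e$. Modulo the reflection, the flow on it is the suspension of $T|_\Lambda$ with roof function $\frac{2L}\e(1+O(\e))$. By the variational principle and Abramov's formula, its topological entropy is at least
\[
\frac{\e\log N}{2L}\,(1-O(\e))\ge\frac{\sqrt3}{8L}-O(\e). \qedhere
\]
\end{proof}

\begin{proof}[Proof of the Corollary]
Choose a smooth closed disc in the domain of $T$ that contains $\cR$ in its interior. On this disc $T$ is an embedding, so it extends to a diffeomorphism of the sphere. The set $\Lambda$ carries an ergodic measure of positive entropy.

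We apply Katok's theorem \cite[Theorem S.5.9]{KH}. It states that, for a $C^2$ diffeomorphism of a compact surface, every neighbourhood of the support of such a measure contains a hyperbolic horseshoe. In a small neighbourhood of $\Lambda$, this is a horseshoe of $T$, and hence of the Poincar\'e map $T^2$. It contains transverse homoclinic points.

An analytic first integral of an analytic surface map is constant near such a horseshoe \cite[Chapter III]{Mo}. An analytic first integral of the flow is then constant on an open subset of $M_\e$. Since $M_\e$ is connected, it is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Apply part 3 of Theorem \ref{thm:passage} to $v=p^-$. For small $\e$, the number $(p^--p^+)/\Delta=\pm i$ does not depend on $\e$. The angle $\vartheta_0$ is continuous in $\e$, and it tends to infinity as $\e\to0$. So there is a sequence $\e_n\to0$ for which $Y+iZ$ is real at the turning point.

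For these values, $Z=W=0$ at the turning point, that is, $p_\rho=p_z=0$. By time reversal, the orbit $\Gamma^-$ then retraces its path. It crosses the equator a second time and falls into the dipole.
\end{proof}

\end{document}
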